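\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{Low-distortion embeddings of graphs with large girth and small diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Ostrovskii found regular graphs with
arbitrarily large girth $g$ and bounded $\ell_1$ distortion. Their
diameters are exponential in $g$. We give two constructions with
diameter $O(g)$. In the first one all degrees are at least $3$, the
$\ell_1$ distortion is bounded, and the Euclidean distortion has the
least possible order $\sqrt g$. This answers a question of N.~Linial
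(2002). In the second one the graphs are $k$-regular, for any fixed
$k\ge3$. They admit uniformly coarse embeddings into a Hilbert space
and have Euclidean distortion $O(g/\sqrt{\log g})$. Hence the girth
conjecture of N.~Linial, E.~London, and Y.~Rabinovich (1995) is false
even for cubic graphs.
\medskip

\begin{definition}
Let $G$ be a finite graph. We write $d_G$ for its path metric
(infinite between different components) and $g(G)$ for its
\emph{girth}, the least length of a cycle. For connected $G$, the
\emph{$\ell_p$ distortion} $c_p(G)$ is the infimum of those $D$ for
which some map $F:V(G)\to\ell_p$ satisfies
\[d_G(x,y)/D\le\|F(x)-F(y)\|_p\le d_G(x,y)\qquad(x,y\in V(G)).\]
\end{definition}

Linial, London, and Rabinovich \cite{LLR95} conjectured that
$c_2(G)=\Omega(g(G))$ whenever all degrees of $G$ are at least $3$.
Linial, Magen, and Naor \cite{LMN02} proved the lower bound
$\Omega(\sqrt{g(G)})$. Open Problems 1 and 7 of \cite{Lin02} ask how
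small $c_2(G)$ and $c_1(G)$ can be for such graphs. The second problem
was solved by Ostrovskii \cite{Ost12}. Using the lifts of Arzhantseva,
Guentner, and \v Spakula \cite{AGS12}, he obtained $k$-regular graphs
with growing girths and $c_1=O(1)$. These lifts turn a graph with $n$
vertices into one with at least $2^{n/2}$ vertices and girth
$O(\log n)$. So the diameter is exponential in the girth, and the
construction does not settle the first problem. We know of no later
progress on that problem.

Our purpose is to make the diameter proportional to the girth. If one
vertex may have large degree, this can be done with optimal orders for
both distortions.

\begin{theorem}\label{T:one}
For every $k\ge3$ there are graphs $G$ of arbitrarily large girth $g$,
in which one vertex has degree at least $k$ and all others have degree
exactly $k$, such that
\[\diam G\le 2g,\qquad c_1(G)\le48,\qquad c_2(G)\le10\sqrt g.\]
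\end{theorem}

Thus the answer to \cite[Open Problem 1]{Lin02} is $\Theta(\sqrt g)$.
Most of the paper is devoted to the regular case, which is harder.

\begin{theorem}\label{T:two}
For every $k\ge3$ there are $c,C>0$ and $k$-regular graphs $G$ of
arbitrarily large girth $g$ such that $\diam G\le Cg$ and, for every
$1\le p<\infty$, some map $F:V(G)\to\ell_p$ satisfies
\begin{equation}\label{E:main}
c\min\{d_G(x,y),\log g\}\le\|F(x)-F(y)\|_p^p\le d_G(x,y).
\end{equation}
In particular, $c_1(G)\le Cg/\log g$ and $c_2(G)\le Cg/\sqrt{\log g}$.
\end{theorem}

If such a graph has $n$ vertices, its girth has the largest possible
order $\log n$, as opposed to $\log\log n$ in \cite{Ost12}. We do not
obtain bounded $\ell_1$ distortion for these graphs: for $p=1$,
\eqref{E:main} is a bilipschitz estimate only up to distances of order
$\log\log n$.
\medskip

From now on $k\ge3$ is fixed. The letters $c,C$ denote positive
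constants which depend only on $k$ and may change from line to line.

\begin{definition}
A graph homomorphism is an \emph{immersion} if it is injective on the
edges at each vertex. If it is bijective on the edges at each vertex,
its domain is a \emph{lift} of its target. A walk is \emph{reduced} if
it never backtracks. A set of edges is \emph{$R$-separated} if any two
of its edges are at distance greater than $R$.
\end{definition}

Immersions preserve reduced walks, so lifting does not decrease the
girth.

\begin{definition}
A graph $G$ is \emph{$(h,s)$-Hamming} if its vertices can be
represented by words of equal length so that the number $\rho(x,y)$ of
positions in which $x$ and $y$ differ satisfies
\[\min\{d_G(x,y),h\}\le\rho(x,y)\le s\,d_G(x,y).\]
\end{definition}

Both theorems use the fact that such a graph can be rewired along a
separated set of edges without losing its embedding at scale $h$. For
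a related truncation of $\ell_1$ metrics see \cite{MN15}.

\begin{lemma}\label{L:rewire}
Let $h,s$ be positive integers and let $G$ be $(h,s)$-Hamming with
$g(G)>4h+1$. Let $D\ne\emptyset$ be a $4h$-separated set of edges, $Z$
the set of their ends, and $T$ a forest with $V(T)\cap V(G)=Z$. Let
$d$ be the metric of $\widehat G=(G-D)\cup T$. Then for every
$1\le p<\infty$ there is $F:V(\widehat G)\to\ell_p$ with
\[\tfrac12\min\{d(x,y),h\}\le\|F(x)-F(y)\|_p^p\le(s+1)\,d(x,y).\]
\end{lemma}

\begin{proof}
We define a random partition of $V(\widehat G)$. Choose $\tau$
uniformly in $\{h,\dots,2h-1\}$. Call $x$ \emph{inner} if $x\in V(T)$
or $d_G(x,Z)\le\tau$, and \emph{outer} otherwise. In $G-D$ the vertices
of $Z$ are more than $4h$ apart. Therefore the balls of radius $\tau$
around them induce disjoint, mutually nonadjacent trees, and the inner
vertices induce a forest in $\widehat G$. Delete each edge of this
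forest independently with probability $1/h$, and take the components
as parts. Next, select each position of the words independently with
probability $1/h$. Put two outer vertices in the same part if they
agree in all selected positions.

An edge of $\widehat G$ has exactly one inner end with probability at
most $1/h$. For any other value of $\tau$ it is cut with probability
at most $s/h$. So $x$ and $y$ are separated with probability at most
$(s+1)d(x,y)/h$.

For the lower bound fix $\tau$ and put $j=\min\{d(x,y),h\}$. If
exactly one of $x,y$ is inner, they are separated. If both are inner,
the forest contains at most one $xy$-path, and it has at least $j$
edges. If both are outer, any path of length at most $h$ joining them
in $G$ avoids $Z$ and so lies in $\widehat G$; hence $\rho(x,y)\ge j$.
In every case the probability of separation is at least
$1-(1-1/h)^j\ge j/(2h)$.

For every partition $\mathcal P$ and every part $A$ of it, give $F(x)$
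the coordinate $(h\Pr[\mathcal P]/2)^{1/p}\mathbf 1_A(x)$. Then
$\|F(x)-F(y)\|_p^p$ is $h$ times the probability of separation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:one}]
Given $h$, take a connected $k$-regular graph $G_0$ with girth greater
than $4h+1$ and at least $k^{4h+3}$ vertices \cite{ES63}. Let $G$ be
its lift used in \cite{AGS12,Ost12}. It is a component of the graph on
$V(G_0)\times\F_2^{E(G_0)}$ in which $(v,z)$ is joined to
$(v',z+\mathbf 1_e)$ for each edge $e=vv'$. For vertices $(v,z)$ and
$(v',z')$ of $G$, the edge set $z+z'$ has odd degree exactly at $v$
and $v'$, or nowhere if $v=v'$. If it has fewer than $h$ edges, it is
a forest, hence a $vv'$-path, and the lift of this path joins the two
vertices. So the words $z$ show that $G$ is $(h,1)$-Hamming.

Let $D$ be a maximal $4h$-separated set of edges of $G$. Each vertex
is within distance $4h+1$ of the set $Z$ of their ends, so $|Z|\ge k$.
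Let $T$ be the star joining a new vertex to all of $Z$. Then
$\widehat G$ has the required degrees, its girth $g$ is at least
$4h+2$, and its diameter is at most $8h+4\le\min\{2g,12h\}$. Lemma
\ref{L:rewire} gives
$d(x,y)/24\le\|F(x)-F(y)\|_p^p\le2d(x,y)$. Therefore
$c_p(\widehat G)\le48^{1/p}(2g)^{1-1/p}$.
\end{proof}

\begin{remark}
The lower bound of \cite{LMN02} does not need regularity. If all
degrees are at least $3$, the stationary random walk $(\xi_t)$
satisfies $\mathbb E\,d_G(\xi_0,\xi_t)\ge t/3$ for $t<g(G)/2$. By
\cite{Bal92}, $\mathbb E\|F(\xi_t)-F(\xi_0)\|_2^2\le
t\,\mathbb E\|F(\xi_1)-F(\xi_0)\|_2^2$ for every $F$. Hence
$c_2(G)\ge\sqrt t/3$.
\end{remark}

We turn to Theorem \ref{T:two}. Starting from an expander $X$ with $m$
vertices, we construct graphs
\[\widetilde G\longrightarrow Q\longrightarrow B\longrightarrow X.\]
The last map is an immersion and the other two are lifts. All
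projections to $X$ are denoted by $\pi$. The vertices of
$\widetilde G$ are words indexed by $E(X)$, and their Hamming distance
equals their graph distance up to the scale $g(X)\ge c\log m$. The
graph $B$ forces every long reduced walk to rewrite a fixed proportion
of the word. As a result, such a walk closes up with probability at
most a fixed negative power of the number of words, and
$\widetilde G$ has few short cycles. At the end we destroy these
cycles and reduce the diameter by means of Lemma \ref{L:rewire}.
\medskip

Put $r=k+1$ and fix $a_1,\dots,a_r\in SL_2(\mathbb Z)$ which freely
generate a free group. Let $X$ be the Cayley graph of $SL_2$ over a
large prime field, with edges $\{v,va_i\}$, and let $m=|V(X)|$. We
always assume that $m$ is sufficiently large. A word of length $\ell$
in the $a_i^{\pm1}$ has entries bounded by $C^\ell$, so
$g(X)\ge c\log m$, as in \cite{Mar82}.

We use the theorem of Bourgain and Gamburd \cite[Theorem 1]{BG08}: if
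a finite subset of $SL_2(\mathbb Z)$ generates a nonabelian free
group, then its reductions modulo all large primes generate $SL_2$,
and the spectral gaps of the resulting Cayley graphs are bounded away
from zero.

Let $E_0$ be the set of the $4m$ edges $\{v,va_i\}$ with $i\le4$. For
$A\subset E_0$ put
\[M_Af(v)=\frac14\sum_{i\le4,\ \{v,va_i\}\notin A}f(va_i).\]
Norms of functions on $V(X)$ are taken in $L_2$ of the uniform
probability measure.

\begin{lemma}\label{L:norm}
There is $\beta<1$, independent of $m$, such that $\|M_A\|\le\beta$
whenever $|A|=m$.
\end{lemma}

\begin{proof}
It suffices to consider $f\ge0$ with $\|f\|=1$. Put
$\varepsilon=\|f-\mathbb Ef\|$. The cited theorem, applied to
$\{a_1^{-1}a_j:j=2,3,4\}$, gives
\[\|M_Af\|^2\le\|M_\emptyset f\|^2
=1-\frac1{16}\sum_{i<j\le4}\|f(\cdot\,a_i)-f(\cdot\,a_j)\|^2
\le1-c\varepsilon^2.\]
Also $\|M_Af\|\le\|M_A1\|+\varepsilon\le\sqrt{3/4}+\varepsilon$. The
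smaller of these two bounds stays away from $1$.
\end{proof}

We also need graphs of large girth which are defined by matrices in
characteristic $2$. Represent $\F_{2^n}$ as $\F_2[t]$ modulo an
irreducible polynomial of degree $n$, and put
\[E^+(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\quad
E^-(a)=\begin{pmatrix}1&0\\a&1\end{pmatrix},\quad
u_i=E^+(t^i)E^-(t^i)\quad(1\le i\le k).\]
Let $H(n)$ be the bipartite graph on two copies of $SL_2(\F_{2^n})$ in
which $u$ from the first copy is joined to $uu_1,\dots,uu_k$ from the
second.

\begin{observation}\label{O:girth}
If $n=k(\ell+2)$, then $g(H(n))>\ell$.
\end{observation}

\begin{proof}
A cycle of length $2j\le\ell$ gives a relation
$u_{i_1}u_{i_2}^{-1}\cdots u_{i_{2j}}^{-1}=1$ with consecutive indices
distinct. Its left side is the alternating product
\[E^+(t^{i_1})E^-(t^{i_1}+t^{i_2})E^+(t^{i_2}+t^{i_3})\cdots
E^+(t^{i_{2j}})\]
of $2j+1$ factors, whose arguments have degrees in $[1,k]$. Multiply
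the row $(1,0)$ by these factors over $\F_2[t]$. Each factor raises
the maximal degree of the entries by the degree of its argument. The
final degree lies in $[1,n-1]$, so the result is not $(1,0)$ in
$\F_{2^n}$.
\end{proof}

Put $L=2m^5$, $n_1=k(m+2)$, $n_2=k(L+2)$,
$\Gamma_j=SL_2(\F_{2^{n_j}})$, and $\Gamma=\Gamma_1\times\Gamma_2$. We
regard each $u_i$ as an element of $\Gamma$, and functions on
$\Gamma_j$ as functions on $\Gamma$. Let $W_j$ be the space of
functions $\Gamma_j\to\F_2$ of the form $\operatorname{Tr}P$, where
$P$ is a polynomial of degree at most $L$ in the four matrix entries
and $\operatorname{Tr}:\F_{2^{n_j}}\to\F_2$ is the field trace. Let
$W$ be the span of the products $f_1f_2$ with $f_j\in W_j$. These
three spaces contain the constants, are invariant under right
translations, and have dimensions at most $m^C$. By interpolation,
each of them realizes arbitrary values at any $L$ points of its group.
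\medskip

Now we define $B$. Let $s\ge3$ be an integer to be chosen below. Let
$\Theta$ consist of two vertices $\alpha,\omega$ joined by $k$
internally disjoint paths of length $s$. The vertices of the $i$th
path are $(i,0)=\alpha,(i,1),\dots,(i,s)=\omega$. For $1\le i\le k$
and $1<j<s$ choose two functions $f_{ij},f'_{ij}\in W_1$. For
$u\in\Gamma$, let $a(i,j,u)\in\{a_1,\dots,a_4\}$ be the letter encoded
by the two bits $f_{ij}(u),f'_{ij}(u)$. Put
$a(i,1,u)=a(i,s,u)=a_i$. The graph $B$ has vertex set
$V(\Theta)\times\Gamma\times V(X)$. For $1\le j\le s$ we join
\[\big((i,j-1),u,v\big)\quad\text{to}\quad
\big((i,j),u',v\,a(i,j,u)\big),\]
where $u'=u$ if $j<s$, and $u'=uu_i$ if $j=s$.

The graph $B$ is a lift of $\Theta$. It is also a lift of the graphs
obtained from $H(n_1)$ and $H(n_2)$ by subdividing each edge into $s$
edges. So $g(B)>L$. The projection $\pi:B\to X$ is an immersion.
Indeed, the letters leaving a vertex are $a_1,\dots,a_k$ above
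$\alpha$, their inverses above $\omega$, and one positive and one
negative letter elsewhere.

\begin{lemma}\label{L:spread}
There are $s=s(k)$ and a choice of the functions $f_{ij},f'_{ij}$ such
that the projection of every reduced walk of length $\ell_0=s(m+1)$ in
$B$ misses fewer than $m$ edges of $E_0$.
\end{lemma}

\begin{proof}
Choose the functions independently and uniformly from $W_1$. Fix a
path of length $m$ in $H(n_1)$, a vertex $v$ of $X$, and a set
$A\subset E_0$ with $|A|=m$. The letters along the subdivided path
determine a walk in $X$ starting at $v$. Since $m\le L$, the $(s-2)m$
random letters involved are independent and uniform. So the
probability that the walk avoids $A$ is at most the value at $v$ of
a product of operators applied to the function $1$. Of these
operators, $(s-2)m$ are equal to $M_A$ or $M_A^*$, and the others are
translations. By Lemma \ref{L:norm}, this value is at most
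$\sqrt m\,\beta^{(s-2)m}$.

There are at most $2\cdot2^{3n_1}k^m\cdot m\cdot2^{4m}\le C^m$ choices
of the path, $v$, and $A$, where $C$ does not depend on $s$. If $s$ is
a large constant, then with positive probability none of these events
occurs. It remains to note that a reduced walk of length $\ell_0$ in
$B$ passes through $m$ consecutive subdivided edges, and these form a
path in $H(n_1)$ by Observation \ref{O:girth}.
\end{proof}

We fix this choice. Let $U$ be the space of functions
$f:V(B)\to\F_2$ such that $f(\sigma,\cdot\,,v)\in W$ for all $\sigma$
and $v$. Let $\delta_b\in U^*$ be the evaluation at $b$. We have
$\dim U\le m^C$, and the evaluations at any $L$ distinct vertices are
linearly independent. For an oriented edge $e=vv'$ of $X$, let $B_e$
be the set of those $b\in\pi^{-1}(v)$ which are incident with an edge
above $e$. We write $be$ for the other end of that edge.

\begin{lemma}\label{L:linear}
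Let $e=vv'$ and $R\subset B_e$.

{\rm(a)} If $b\in\pi^{-1}(v)$ and $\delta_b=\sum_{b'\in R}\delta_{b'}$,
then $b\in B_e$.

{\rm(b)} If $\sum_{b\in R}\delta_b=0$, then
$\sum_{b\in R}\delta_{be}=0$.
\end{lemma}

\begin{proof}
Fix $\sigma\in V(\Theta)$. The letter of $e$ determines which edge of
$\Theta$, if any, can be used to leave $\sigma$ above $e$. Hence the
set of $u$ with $(\sigma,u,v)\in B_e$ is empty, or is $\Gamma$, or is
obtained by prescribing the values of two functions from $W$. So for
$b\in\pi^{-1}(v)\setminus B_e$ there is $f\in U$ which vanishes on
$B_e$ and satisfies $f(b)=1$. This proves (a).

For fixed $\sigma$, the map $b\mapsto be$ acts on the coordinate $u$
by a fixed right translation. Therefore, for $f\in U$, the function
$b\mapsto f(be)$ on $B_e$ extends to an element of $U$. This proves
(b).
\end{proof}

The next lift is a version of the lift of \cite{AGS12,Ost12} with
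twisted coefficients, in the spirit of the Fox calculus \cite{Fox53}.
Consider pairs $(b,z)$ with $b\in V(B)$ and
$z=(z_e)\in(U^*)^{E(X)}$. For each edge $bb'$ of $B$ above $e$, join
$(b,z)$ to $(b',z')$, where $z'$ is obtained by adding
$\delta_b+\delta_{b'}$ to $z_e$. Let $Q$ be a connected component of
this lift of $B$. For $x=(b,z)\in V(Q)$ and $v\in V(X)$, define the
\emph{label} $\lambda_v(x)=(z_e)_{e\ni v}$. It changes only along
edges whose projections are incident with $v$.

\begin{lemma}\label{L:Q}
{\rm(a)} Let $(b,z),(b',z')\in V(Q)$ and $S=\{e:z_e\ne z'_e\}$. If
$|S|<g(X)$, then these vertices are joined by a path of length $|S|$
lying above $S$. In particular, $z$ determines $b$, and
$\log|V(Q)|\le m^C$.

{\rm(b)} Let $x_0,x_1,\dots$ be a reduced walk in $Q$. If
$\pi(x_{i-1})=\pi(x_{j-1})=v$ and $0<j-i<L$, then
$\lambda_v(x_i)\ne\lambda_v(x_j)$.
\end{lemma}

\begin{proof}
(a) Put $\zeta_e=z_e+z'_e$. For $\zeta\in U^*$, let
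$\zeta^v(f)=\zeta(f\,\mathbf 1_{\pi^{-1}(v)})$. Following any walk
between the two vertices, we see that
$\sum_e\zeta_e=\delta_b+\delta_{b'}$. We also see that for each
oriented edge $e=vv'$ there is $R\subset B_e$ with
\[\zeta_e=\zeta_e^v+\zeta_e^{v'},\qquad
\zeta_e^v=\sum_{a\in R}\delta_a,\qquad
\zeta_e^{v'}=\sum_{a\in R}\delta_{ae}.\]
By Lemma \ref{L:linear}(b), both summands are nonzero when $e\in S$.

We use induction on $|S|$. If $S=\emptyset$, then
$\delta_b=\delta_{b'}$, so $b=b'$. Otherwise $S$ is a forest with at
least two leaves. If $v$ is a leaf and $e$ is its edge, then
$(\delta_b+\delta_{b'})^v=\zeta_e^v\ne0$. Hence the leaves are
$\pi(b)$ and $\pi(b')$, and these are distinct. At $v=\pi(b)$ we get
$\zeta_e^v=\delta_b$. Lemma \ref{L:linear}(a) gives $b\in B_e$, and
Lemma \ref{L:linear}(b), applied to $R\triangle\{b\}$, gives
$\zeta_e=\delta_b+\delta_{be}$. So the step from $(b,z)$ above $e$
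removes $e$ from $S$.

(b) The walk $x_i,\dots,x_j$ projects to a path in $B$ with at most
$L$ vertices. Let $e\ni v$ be the projection to $X$ of its last edge.
Since $\pi$ is an immersion, the edges of this path above $e$ are
pairwise disjoint. So $z_e$ changes by a nonempty sum of evaluations
at no more than $L$ distinct vertices. Such a sum is nonzero.
\end{proof}

The last lift is nonlinear. Its vertices are the words of a Tanner
type code \cite{Tan81} in which one constraint is dropped. The dropped
constraint moves as in the worm algorithm \cite{PS01}. Fix a power
$\gamma$ of $m$ with $m^6\le\gamma\le m^C$ and $|V(Q)|\le k^\gamma$,
and put $q=k^{8s\gamma/m}$. For each $v\in V(X)$, each label
$\lambda$, and each edge $e\ni v$, choose a permutation
$\theta_{v,\lambda,e}$ of $\mathbb Z_q$. The \emph{equation}
$(v,\lambda)$ for $y\in\mathbb Z_q^{E(X)}$ is
\[\sum_{e\ni v}\theta_{v,\lambda,e}(y_e)=0.\]
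Each of its variables is uniquely determined by the others.

The vertices of $\widetilde G$ are the pairs $(x,y)$, where
$x\in V(Q)$ and $y$ satisfies the equations $(v,\lambda_v(x))$ for all
$v\ne\pi(x)$. Such $y$ exist, since the equations can be solved along
a spanning tree of $X$ rooted at $\pi(x)$. We join $(x,y)$ to
$(x',y')$ if $xx'$ is an edge of $Q$ and $y,y'$ agree outside its
projection $e$. Thus a step from $x$ to $x'$ acts by the following
rule:
\begin{equation}\label{E:rule}
\text{change $y_e$ so that the equation $(v,\lambda_v(x'))$ holds,
where $v=\pi(x)$.}
\end{equation}
The other equations required at $x'$ are not affected. So
$\widetilde G$ is a lift of $Q$, and
\begin{equation}\label{E:size}
g(\widetilde G)>L,\qquad|V(\widetilde G)|\le q^{(r+1)m}\le e^{C\gamma}.
\end{equation}

\begin{lemma}\label{L:hamming}
The graph $\widetilde G$ is $(g(X),1)$-Hamming.
\end{lemma}

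\begin{proof}
Represent a vertex by the word $((z_e,y_e))_{e\in E(X)}$. A step
changes one position. Suppose that $(x,y)$ and $(x',y')$ differ in a
set $S$ of fewer than $g(X)$ positions. Lifting the path from Lemma
\ref{L:Q}(a), we pass in at most $|S|$ steps from $(x,y)$ to a vertex
$(x',y'')$ such that $y''$ and $y'$ agree outside $S$. If
$y''\ne y'$, the edges on which they differ form a forest with a leaf
$v\ne\pi(x')$. Then $y'$ and $y''$ cannot both satisfy the equation
$(v,\lambda_v(x'))$. Hence $y''=y'$.
\end{proof}

The following lemma is the main step. Its proof exposes random
permutations along walks, a method going back to \cite{BS87}.

\begin{lemma}\label{L:cycles}
The permutations can be chosen so that, for each $\ell\le s\gamma$,
every vertex of $\widetilde G$ lies on at most $e^{\ell/(sm)}$ cycles
of length $\ell$.
\end{lemma}

\begin{proof}
Put $J=4r+8$ and $N=Js\gamma\le m^C$. An \emph{experiment} is given by
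$x\in V(Q)$, any $y\in\mathbb Z_q^{E(X)}$, and a list of at most $J$
walks in $Q$ which start at $x$ and have lengths at most $s\gamma$. We
run the walks one after another by the rule \eqref{E:rule}, starting
each of them from the same word $y$.

Consider a step which leaves $v\in V(X)$ along $e$. Its \emph{inputs}
are the current pairs $(e',y_{e'})$ with $e'\ni v$, $e'\ne e$. Its
\emph{output} is the new pair $(e,y_e)$. The step is \emph{free} if
one of its inputs has not occurred, as an input or an output, in any
earlier step with the same equation. A free step is a \emph{collision}
if its output belongs to the initial word or was the output of an
earlier step. The other free steps are \emph{fresh}.
\medskip

\emph{Step 1. The permutations can be chosen so that every experiment
has fewer than $Jm$ collisions.}

Choose them independently and uniformly. Fix an experiment and reveal
the values of the permutations as they are used. At a free step one of
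the terms $\theta_{v,\lambda,e'}(y_{e'})$ is not yet revealed. Given
the past and all other permutations, this term is uniform on a set of
size at least $q-N$, and the output is an injective function of it. So
the conditional probability of a collision is at most $(N+1)/(q-N)$.
Since $q\ge2^m$, the probability of $Jm$ or more collisions is at most
\[\left(\frac{N(N+1)}{q-N}\right)^{Jm}\le q^{-Jm/2}.\]
Adding trivial walks, we may assume that there are exactly $J$ walks.
There are at most $q^{(r+1)m}$ pairs $(x,y)$ and at most
$k^{2s\gamma}=q^{m/4}$ choices for each walk. The total probability of
failure is at most $q^{m(r+1-J/4)}<1$.
\medskip

Fix such permutations and a vertex $(x,y)$ of $\widetilde G$. Choose a
longest list $w_1,\dots,w_j$, possibly empty, for which each walk
contains at least $m$ collisions in the experiment starting at
$(x,y)$. By Step 1, $j<J$. Let $w$ be the projection to $Q$ of a cycle
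of length $\ell\le s\gamma$ starting at $(x,y)$, and append $w$ to the
list. The walk $w$ is reduced, it contains fewer than $m$ collisions,
and it returns the word to $y$.
\medskip

\emph{Step 2. The walk $w$ does not contain $\ell_0$ consecutive fresh
steps.}

Suppose that it does, and take the run of $\ell_0$ fresh steps which
ends last. At each later moment, let $Y$ be the set of edges of $E_0$
whose current values were produced by fresh steps during or after this
run. At the end of the run $|Y|>3m$, by Lemma \ref{L:spread}. Since
$X$ has $m$ vertices, the cycle space of $Y$ has dimension greater
than $2m$.

Consider the next $2m\ell_0$ steps, or all remaining steps if there
are fewer. Any of them which has an input on an edge of $Y$ is free.
Indeed, that input first appeared fewer than $(2m+1)\ell_0<L$ steps
earlier, and by Lemma \ref{L:Q}(b) no step since then has used the
present equation. In particular, a step crossing an edge which lies on
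a cycle of $Y$ is free, because the adjacent edge of the cycle
supplies an input. Unless the step is a collision, the crossed edge
stays in $Y$. Crossing any other edge does not destroy a cycle of $Y$.
So the dimension of the cycle space can drop only at collisions, and
by at most one at each. It therefore remains greater than $m$.

While $Y\ne\emptyset$, the current word differs from $y$. Hence $w$
does contain $2m\ell_0$ further steps. Divide them into $m$ blocks of
length $2\ell_0$. One of the blocks has no collision. At its start
more than $m$ edges of $E_0$ lie on cycles of $Y$, and they remain on
these cycles throughout the block. By Lemma \ref{L:spread}, one of
them is crossed in the first half of the block, and this step is
fresh.

The step following a fresh step is always free: the projection of $w$
to $X$ is reduced, so the new output is an input of the next step,
whose equation belongs to a different vertex. Thus the entire second
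half of the block is fresh. This contradicts the choice of the run.
\medskip

\emph{Step 3. Counting the walks $w$.}

The last step of $w$ is not fresh, so each maximal run of fresh steps
is followed by a collision. By Step 2, $w$ has at most
$\mu=m\ell_0\le Cm^2$ free steps.

Let $\mathcal E$ consist of the equations used by $w_1,\dots,w_j$ and
the $m$ equations $(v,\lambda_v(x))$. This set does not depend on $w$.
Call a step of $w$ \emph{exceptional} if its equation is not in
$\mathcal E$ and was not used earlier in $w$. Exceptional steps are
free, so there are at most $\mu$ of them. Given their positions, cut
the rest of $w$ in a fixed way into at most $\mu+1+2\ell/L$ pieces of
length at most $L/2$. Since $g(Q)>L$, each piece is determined by its
ends.

Let $x'$ be the final vertex of a piece and let $v\ne\pi(x')$. The
label at $v$ has not changed since the projection of $w$ last left
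$v$, or since the start if it never visited $v$. Hence the equation
$(v,\lambda_v(x'))$ belongs to $\mathcal E$ or was used in $w$ before
the piece. There are at most $3N$ such equations. The labels
$\lambda_v(x')$ with $v\ne\pi(x')$ contain all coordinates $z_e$, so
they determine $x'$ by Lemma \ref{L:Q}(a). Thus, given the preceding
part of $w$, there are at most $m(3N)^m$ choices for a piece. We have
$\ell>L=2m^5$ by \eqref{E:size}, so the number of walks $w$ is at most
\[\big((\ell+1)k\big)^{\mu}\big(m(3N)^m\big)^{\mu+1+2\ell/L}
\le\exp\Big(\frac{C\ell\,m^3\log m}{L}\Big)\le e^{\ell/(sm)}.\]
Each $w$ has only one lift starting at $(x,y)$, and the lemma follows.
\end{proof}

Since $\widetilde G$ is a lift of $\Theta$, it is obtained from a
$k$-regular graph $G$ by subdividing each edge into $s$ edges. Put
$h=\lfloor c\log m\rfloor$ and $\Delta=k^{4h+3}$, with $c$ so small
that $h\le g(X)$ and $9\Delta^3\le\sqrt m$. By \eqref{E:size} and
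Lemmas \ref{L:hamming} and \ref{L:cycles}, the graph $G$ has the
following properties.

\begin{itemize}
\item It is $(h,s)$-Hamming, $g(G)\ge m$, and $|V(G)|\le e^{C\gamma}$.
\item For each $\ell\le\gamma$, every vertex lies on at most
$e^{\ell/m}$ cycles of length $\ell$.
\end{itemize}

\begin{lemma}\label{L:hit}
There is a $4h$-separated set $D\subset E(G)$ with $g(G-D)>\gamma$.
\end{lemma}

\begin{proof}
Let $\mathcal N(e)$ be the set of edges within distance $4h$ of $e$.
Then $|\mathcal N(e)|\le\Delta$. Mark the edges independently with
probability $1/\Delta$, and put $e$ in $D$ if it is the only marked
edge of $\mathcal N(e)$. The set $D$ is $4h$-separated, and
$\Pr[e\in D]\ge1/(3\Delta)$. A cycle of length $\ell$ contains at
least $\ell/\Delta^2$ edges whose sets $\mathcal N(e)$ are disjoint.
So it misses $D$ with probability at most
$\exp(-\ell/(3\Delta^3))\le\exp(-3\ell/\sqrt m)$.

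We apply the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS08}. It states
that finitely many events $A_i$ can all be avoided if there are
weights $x_i\in[0,1)$ with $\Pr[A_i]\le x_i\prod_j(1-x_j)$, the
product being over the neighbors of $i$ in a dependency graph. Give a
cycle of length $\ell\le\gamma$ the weight $\exp(-2\ell/\sqrt m)$. The
cycles through a fixed edge have total weight at most
$\sum_{\ell\ge m}\exp(\ell/m-2\ell/\sqrt m)\le1/m$. The event for a
cycle of length $\ell$ shares marks only with the events for cycles
meeting a set of at most $\ell\Delta^2$ edges. So the product is at
least $\exp(-2\ell\Delta^2/m)\ge\exp(-\ell/\sqrt m)$, as required.
\end{proof}

Enlarge $D$ to a maximal $4h$-separated set, and let $Z$ be the set of
ends of its edges. The second half of the next proof is a switching
argument in the manner of Erd\H os and Sachs \cite{ES63}.

\begin{lemma}\label{L:match}
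There is a perfect matching $T$ on $Z$ such that
$\widehat G=(G-D)\cup T$ satisfies $g(\widehat G)\ge c\gamma$ and
$\diam\widehat G\le C\gamma$.
\end{lemma}

\begin{proof}
In $G-D$ the vertices of $Z$ have degree $k-1$ and are pairwise
nonadjacent, while all others have degree $k$. So a ball of radius
$R\le\gamma/4$ is a tree with at least $2^{\lfloor R/2\rfloor}$
vertices. Every vertex is within distance $4h+1$ of $Z$. Put
$K=\lceil2^{\gamma/10}\rceil$. Each ball of radius $\gamma/4$ then
contains at least $2^{\gamma/8-2h-2}k^{-4h-2}\ge3K$ vertices of $Z$.

Take a maximal set of vertices $x_1,\dots,x_n$ whose pairwise
distances in $G-D$ exceed $\gamma$. The balls of radius $\gamma/4$
around them are disjoint. Since $n\le e^{C\gamma}$, the indices can be
arranged in a rooted tree of depth at most $C$ in which each index has
at most $K$ children. Treat the edges $ij$ of this tree in turn.
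Choose an unmatched vertex of $Z$ in each of the two balls, and join
these vertices if their distance in the current graph exceeds
$\gamma$. In either case $x_i$ and $x_j$ are now within distance
$2\gamma$. The resulting graph $G'$ has girth greater than $\gamma$
and diameter at most $C\gamma$. Each ball loses at most $K+1$
unmatched vertices, so the choices are possible. At least $K$ vertices
of $Z$ remain unmatched, and their number is even.

Take an integer $\gamma'$ with $c\gamma\le\gamma'\le\gamma$ and
$4k^{\gamma'+1}<K$. Add to $G'$ a perfect matching of the remaining
vertices which maximizes the girth $\ell$ and, subject to this,
minimizes the number of cycles of length $\ell$. Suppose that
$\ell\le\gamma'$. Then a shortest cycle contains an edge $ab$ of this
matching. At most $2k^{\gamma'+1}<K/2$ vertices are within distance
$\gamma'$ of $ab$, so another edge $a'b'$ of the matching is farther
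away. Replace these two edges by $aa'$ and $bb'$.

A cycle using a new edge either contains an old path from $\{a,b\}$ to
$\{a',b'\}$, or contains both new edges and an old $ab$-path other
than the edge $ab$. In both cases it is longer than $\ell$. So we have
destroyed a cycle of length $\ell$ and created none of length at most
$\ell$. This contradiction shows that $\ell>\gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:two}]
The graph $\widehat G$ of Lemma \ref{L:match} is $k$-regular. Its
girth $g$ satisfies
$c\gamma\le g\le2\diam\widehat G+1\le C\gamma$. Therefore
$g\to\infty$ as $m\to\infty$, and $\diam\widehat G\le Cg$. Since
$\gamma\le m^C$, we also have $h\ge c\log g$. A matching is a forest,
so Lemma \ref{L:rewire} applies and, after rescaling, gives
\eqref{E:main}. The map $F$ is $1$-Lipschitz on edges. Hence
\[c_p(\widehat G)\le\max_{1\le d\le Cg}
\frac{d}{(c\min\{d,\log g\})^{1/p}}\le\frac{Cg}{(\log g)^{1/p}}.
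\qedhere\]
\end{proof}

\begin{remark}[Coarse embeddings]
Distances in the graphs of Theorem \ref{T:two} do not exceed $Cg$. So
for $p=2$ the estimate \eqref{E:main} implies
\[c\sqrt{\log(1+d_G(x,y))}\le\|F(x)-F(y)\|_2\le\sqrt{d_G(x,y)}.\]
Thus, for every $k\ge3$, there is a sequence of $k$-regular graphs
with logarithmic girth and bounded diameter-by-girth ratio whose
members admit uniformly coarse embeddings into a Hilbert space. See
\cite{AB18} for the role of these two conditions in geometric group
theory. The graphs of \cite{AGS12,Ost12} satisfy neither of them. Like
those graphs, ours give a space without property A, by Willett's
theorem on graphs with large girth \cite{Wil11}.
\end{remark}

\begin{remark}[The remaining problem]
We do not know whether, for fixed $k\ge3$, there are $k$-regular
graphs with $g\to\infty$, diameter $O(g)$, and $c_1=O(1)$. Such graphs
would have $c_2=O(\sqrt g)$. For regular graphs our result leaves a
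gap between $\sqrt g$ and $g/\sqrt{\log g}$. The scale $\log g$ in
\eqref{E:main} comes from the girth of $X$, which is at most
$C\log m$.
\end{remark}

\end{document}
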